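\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dist}{dist}
\newcommand{\udim}{\underline{\dim}\,}
\newcommand{\OV}{\overline{O}_V}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Aff}{\mathbb{A}}
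\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ul}{\underline{\lambda}}

\title{Syzygies of quiver orbit closures and the Euler form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an equivariant free resolution, with terms given in closed form, for the orbit closure of any preprojective representation of any quiver without oriented cycles. It shows that these varieties are normal with rational singularities, even when the quiver is wild. For every representation of every Dynkin quiver we then bound the homological degree of a minimal syzygy from below, in terms of its weight and the Euler form. This extends inequalities of Sutar and of L\H{o}rincz and Weyman from $1$-step orbit closures to all orbit closures.
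\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

Throughout, $K$ is an algebraically closed field of characteristic zero and $Q=(Q_0,Q_1)$ is a finite quiver without oriented cycles. An arrow $a$ goes from $ta$ to $ha$. A \emph{representation} $M$ consists of finite dimensional spaces $M_x$ and linear maps $M_a:M_{ta}\to M_{ha}$. We write $S_x$ for the simple representation at $x$, $P_x$ for its projective cover, and $\tau$ for the Auslander--Reiten translation. A representation $V$ is \emph{preprojective} if $\tau^nV=0$ for some $n$. Over a Dynkin quiver every representation is preprojective. The \emph{Euler form} is
\[E_Q(u)=\sum_{x\in Q_0}u_x^2-\sum_{a\in Q_1}u_{ta}u_{ha}.\]

Given a dimension vector $d$, put $W_x=K^{d_x}$. The group $GL(d)=\prod_xGL(W_x)$ acts on the space $\Rep(Q,d)=\bigoplus_a\Hom(W_{ta},W_{ha})$, whose coordinate ring is $A=\Sym(\bigoplus_aW_{ta}\otimes W_{ha}^*)$. The orbit closure $\OV$ of a preprojective $V\in\Rep(Q,d)$ is a cone. So $K[\OV]$ has a minimal graded free resolution $\bF_\bullet$, with $\bF_i=A\otimes\Tor_i^A(K[\OV],K)$. By a \emph{weight of $\bF_i$} we mean a weight $\mu=(\mu_v)$ of the diagonal torus of $GL(d)$ on this Tor group. Here $v$ runs over the standard basis vectors of all the $W_x$, and $x(v)$ denotes the vertex of $v$.

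For the quiver $A_2$ the complex $\bF_\bullet$ is Lascoux's resolution of a determinantal variety \cite{La}. Sutar \cite{Su} computed it for Dynkin quivers in which each vertex is a source or a sink, provided that $\OV$ has a $1$-step desingularization. Her main theorem says that a term produced by Bott's algorithm lies in homological degree at least $E_Q(u)$, for a vector $u$ read off from the algorithm. Normality and rational singularities follow. L\H{o}rincz and Weyman \cite{LW} proved such an inequality for $1$-step orbit closures in every orientation. Outside the $1$-step case the vector bundles involved are not semisimple, and the computation is already difficult for equioriented $A_3$ \cite{Lo}. By other methods, all orbit closures of types $A$ and $D$ have rational singularities \cite{ADK,LM,BZ1,BZ2}. Rank conditions define Dynkin orbit closures as sets \cite{Bo}, and they generate the ideals in type $A$ \cite{LM,RZ}.

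We remove the $1$-step hypothesis. Our main result (Theorem \ref{main}) states that if $Q$ is any Dynkin quiver, $V$ is any representation and $\mu$ is any weight of $\bF_i$, then
\begin{equation}\label{eq:main}
i\ \ge\ \min_{u\in\mathbb{N}^{Q_0}}\Big(E_Q(u)+\sum_v\big(|\mu_v|-u_{x(v)}\big)_+\Big),
\end{equation}
where $z_+=\max(z,0)$. Equality occurs with $i$ arbitrarily large for every Dynkin diagram other than $A_1$ (Example \ref{ex:sharp}). The theorem also has a version for preprojective representations of arbitrary quivers, wild ones included. It rests on a free resolution $\bG_\bullet$ of $K[\OV]$ whose terms are given in closed form (Theorem \ref{thm:res}). This resolution shows that all preprojective orbit closures are normal, have rational singularities, and have ideals generated by minors. The same properties hold for preinjective representations, by duality. Some hypothesis on $V$ is needed, since every quiver of infinite type has non-normal orbit closures \cite{Z2,Ch}.

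We obtain $\bG_\bullet$ by gluing Lascoux resolutions, one for each indecomposable representation, along the morphisms between indecomposables. The result is filtered by complexes indexed by representations $T$. Each of these is controlled by a Koszul complex on $\rad\End(T)$, and the Euler form appears when nilpotent endomorphisms are counted by Jordan type.

Two questions are left open. The complex $\bG_\bullet$ is not minimal in general, and we do not determine the multiplicities in $\bF_\bullet$. Also, in Sutar's situation the inequality $i\ge E_Q(u)$ holds with $u$ the vector of Durfee ranks of a highest weight $\mu$. We do not know whether that particular choice works for all source-sink orbit closures.

In Section \ref{sec2} we collect the tools and describe the desingularization. The theorems are proved in Section \ref{sec3} and illustrated in Section \ref{sec4}.

\section{Preliminaries}\label{sec2}

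\subsection{The geometric technique}
We write $\Sc_\lambda$ for the Schur functor of $\lambda$ and $\lambda^\dagger$ for the conjugate partition. The \emph{Durfee rank} of $\lambda$ is the largest $s$ with $\lambda_s\ge s$. Our reference is \cite{We}.

\begin{lemma}\label{bott}
Let $C,R$ be vector spaces of dimensions $c\ge r$, and let $\Aff^\circ\subset\Aff=\Hom(C,R)$ be the set of surjections. Let $\Sigma$ be a rational $GL(R)$-module whose weights have all coordinates $\ge r-c$. Then restriction is a quasi-isomorphism
\[(K[\Aff]\otimes\Sigma)^{GL(R)}\longrightarrow(R\Gamma(\Aff^\circ,\cO)\otimes\Sigma)^{GL(R)}.\]
\end{lemma}

\begin{proof}
We may take $\Sigma=\Sc_\lambda R$. The target is then the cohomology of $\Sc_\lambda$ of the quotient bundle on a Grassmannian. By the Cauchy formula and Bott's theorem, both sides vanish if $r-c\le\lambda_r<0$, and both equal $\Sc_\lambda C$ in degree zero if $\lambda_r\ge0$. Finally, restriction of functions is injective.
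\end{proof}

For a vector space $C$ and a super vector space $N$ we have $\Sym(C\otimes N)=\bigoplus_\lambda\Sc_\lambda C\otimes\Sc_\lambda N$. Schur--Weyl duality gives the following two facts.
\begin{enumerate}
\item[(S1)] If $\lambda^-$ is $\lambda$ with one box removed, then the corresponding component of the comultiplication of $\Sym(C\otimes N)$ is the tensor product of the Pieri inclusions $\Sc_\lambda C\to\Sc_{\lambda^-}C\otimes C$ and $\Sc_\lambda N\to\Sc_{\lambda^-}N\otimes N$, up to a nonzero scalar.
\item[(S2)] If $\lambda^{--}$ is $\lambda$ with two boxes removed from different columns, then the composite of the two Pieri inclusions has nonzero projection to $\Sc_{\lambda^{--}}C\otimes\Sym^2C$.
\end{enumerate}
The first is the branching rule for symmetric groups, and the second follows from Young's seminormal form.

Let $\bS=\Sym(C\otimes C')$ and let $\mathbf{I}_r$ be the ideal of minors of size $r+1$. We regard these as polynomial functors of $C$ and $C'$. If $\dim R=r$, classical invariant theory gives
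\begin{equation}\label{fft}
\bS/\mathbf{I}_r=\Sym(C\otimes R^*\oplus R\otimes C')^{GL(R)}.
\end{equation}
For partitions $\alpha,\beta$ with at most $s$ parts, put
\[\kappa_{r,s}(\alpha,\beta)=(s+\alpha_1,\dots,s+\alpha_s,\underbrace{s,\dots,s}_r,\beta^\dagger_1,\beta^\dagger_2,\dots).\]
Lascoux's theorem \cite{La}, \cite[\S6.1]{We} says that the minimal free resolution $\bL^r$ of $\bS/\mathbf{I}_r$ has terms
\begin{equation}\label{lascoux}
\bL^r_i=\bigoplus_{s^2+|\alpha|+|\beta|=i}\bS\otimes\Sc_{\kappa_{r,s}(\alpha,\beta)}C\otimes\Sc_{\kappa_{r,s}(\beta,\alpha)}C'.
\end{equation}
The differential can only shrink the partitions, so it does not increase their Durfee rank $s$. Let $\bL^{r,s}$ be the subquotient complex with a given value of $s$. Its differential is linear.

\begin{lemma}\label{nonzero}
The differential of $\bL^{r,s}$ is nonzero on each summand with $|\alpha|+|\beta|>0$.
\end{lemma}

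\begin{proof}
For $r=0$, $\bL^r$ is a Koszul complex and we apply (S1). For $r>0$ we use a theorem of Pragacz and Weyman \cite{PW}, in the form of \cite[Theorem 4.3]{Sa}; see also \cite{AW}. It says that the generators of $\bL^{r,s}$ form an irreducible graded module over a general linear Lie superalgebra, whose part of degree $-1$ acts through the differential. A homogeneous vector killed by that part generates a submodule with nothing in lower degrees. So such a vector has the lowest degree.
\end{proof}

\subsection{Preprojective representations}
From now on $V\in\Rep(Q,d)$ is preprojective. Fix $n\ge1$ with $\tau^nV=0$. Let $\cC$ be the category of representations $T$ with $\tau^nT=0$, and let $\cX$ be the finite set of its indecomposables up to isomorphism. Then $\cX$ contains every $P_x$, each $X\in\cX$ has $\End(X)=K$, and $\cX$ has a total order in which $\Hom(X,Y)\neq0$ implies $X\le Y$ \cite[Ch.~VIII]{ASS}.

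We have $T\in\cC$ if and only if $\Hom(\tau^{-n}KQ,T)=0$. Hence $\cC$ is closed under subrepresentations, and it meets each $\Rep(Q,u)$ in an open set consisting of finitely many orbits. If this set is nonempty then one of the orbits is open. Therefore
\begin{equation}\label{positive}
E_Q(\udim T)>0\qquad\text{for }0\ne T\in\cC.
\end{equation}

We work with contravariant linear functors from $\cC$ to finite dimensional vector spaces. Two of them are
\[I(T)=\bigoplus_{x\in Q_0}\Hom(T_x,W_x),\qquad J(T)=\bigoplus_{a\in Q_1}\Hom(T_{ta},W_{ha}).\]
Each $M\in\Rep(Q,d)$ defines a morphism $\delta_M:I\to J$ by $\delta_M(\psi)=(M_a\psi_{ta}-\psi_{ha}T_a)_a$. Its kernel is $\Hom(-,M)$ and its cokernel is $\Ext^1(-,M)$. For $X\in\cX$, let $r_X$ be the rank of $\delta_V$ at $X$.

\begin{lemma}\label{functors}
The functors $I$ and $J$ are injective, and $\Hom(U,J)=\bigoplus_a\Hom(U(P_{ta}),W_{ha})$ for every functor $U$. Every subfunctor of $I$, or of $\Hom(-,Y)$ with $Y\in\cC$, has projective dimension at most one.
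\end{lemma}

\begin{proof}
The first sentence follows from $T_x^*=\Hom(P_x,T)^*$ and Yoneda's lemma. The functor $I$ is the restriction to $\cC$ of $\Hom(-,M)$ for an injective representation $M$. Let $M$ be any representation and let $U\subset\Hom(-,M)$. A surjection $\Hom(-,T)\to U$ with $T\in\cC$ comes from a map $f:T\to M$. Its kernel is $\Hom(-,\ker f)$, which is projective because $\ker f\in\cC$.
\end{proof}

\subsection{Desingularization}
Put $\HH=\Hom(I,J)$ and $\tilde A=K[\HH]$. The affine map $M\mapsto\delta_M$ makes $A$ an $\tilde A$-algebra. Let $\Gr$ be the projective scheme of subfunctors $U\subset I$ with $\dim U(X)=\dim\Hom(X,V)$ for all $X\in\cX$. Define
\[\tilde Z=\{(U,f)\in\Gr\times\HH: f|_U=0\},\qquad Z=\{(U,M)\in\Gr\times\Rep(Q,d):\delta_M|_U=0\}.\]
We will see that $Z$ is a desingularization of $\OV$. Constructions of this kind are due to Zwara \cite{Z1}, to Cerulli Irelli, Feigin and Reineke \cite{CFR}, and to Crawley-Boevey, Pressland and Sauter \cite{CS,PS}. We need to express the cohomology of $Z$ through the invariants of a Koszul complex, in the spirit of \cite{KP}.

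Let $\cB$ be the linear category with objects $\cX\sqcup\{o,\infty\}$, with scalar endomorphisms, and with the morphism spaces
\[\cB(o,X)=I(X),\quad\cB(Y,X)=\Hom(X,Y),\quad\cB(X,\infty)=J(X)^*,\quad\cB(o,\infty)=\HH^*.\]
All other morphism spaces are zero, and the compositions are the natural ones. Order the objects so that morphisms go forward. A covariant $\cB$-module with value $K$ at $o$ and at $\infty$ is the same as a diagram of functors $I\to R\to J$.

Present $\cB$ by its quiver $\Gamma$ and a minimal set of relations $\rho$. We choose the spans of the arrows and of the relations to be $GL(d)$-stable. We also fix an equivariant linear lifting of $\HH^*$ to combinations of paths from $o$ to $\infty$. Let $\tilde\Gamma$ be $\Gamma$ with an extra arrow $\epsilon_\rho:t\rho\to h\rho$ of homological degree one for each relation. Its path category $\tilde\cB$ has the differential $\epsilon_\rho\mapsto\rho$. Put $r_o=r_\infty=1$. Below, $g$ runs over the arrows of $\Gamma$.

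\begin{lemma}\label{category}
\begin{enumerate}
\item The category $\cB$ has global dimension at most two, and every relation ends in $\cX$.
\item The map $\tilde\cB(b,c)\to\cB(b,c)$ is a quasi-isomorphism for all objects $b,c$.
\item For $X\in\cX$ we have $\sum_{hg=X}r_{tg}-r_X\ge\sum_{h\rho=X}r_{t\rho}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend a functor $U$ to a $\cB$-module $\hat U$ by $\hat U(o)=0$ and $\hat U(\infty)=\Hom(U,J)^*$. This operation is exact. It takes $\Hom(-,Y)$ to $\cB(Y,-)$ and $I$ to $\rad\cB(o,-)$. The module $\rad\cB(Y,-)$ is the direct sum of the extension of $\rad(-,Y)$ and of copies of the simple projective $\cB(\infty,-)$. So Lemma \ref{functors} gives (1). The minimal resolutions are therefore
\begin{equation}\label{radical}
0\to\bigoplus_{t\rho=b}\cB(h\rho,-)\to\bigoplus_{tg=b}\cB(hg,-)\to\rad\cB(b,-)\to0.
\end{equation}

Sort the nontrivial paths of $\tilde\Gamma$ starting at $b$ by their first arrow. This identifies their span with the cone of $\bigoplus\tilde\cB(h\rho,-)\to\bigoplus\tilde\cB(hg,-)$. Now (2) follows from \eqref{radical} by descending induction on $b$.

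By \eqref{radical}, the coefficient of $[\cB(X,-)]$ in the Grothendieck class of a module $R$ is
\[\dim R(X)-\sum_{hg=X}\dim R(tg)+\sum_{h\rho=X}\dim R(t\rho).\]
Take $R=\cB(o,-)/\hat U$ with $U=\Hom(-,V)$. Then $\dim R(b)=r_b$ for $b\ne\infty$, and the coefficient is minus the multiplicity of $X$ in $V$. This proves (3).
\end{proof}

Put $R_b=K^{r_b}$, $H=\prod_{X\in\cX}GL(R_X)$ and $\Aff=\bigoplus_g\Hom(R_{tg},R_{hg})$. The Koszul complex on the matrix entries of the relations is
\[\cR=\Sym\Big(\bigoplus_gR_{tg}\otimes R_{hg}^*\Big)\otimes\bigwedge\Big(\bigoplus_\rho R_{t\rho}\otimes R_{h\rho}^*\Big).\]
The chosen lifting of $\HH^*$ makes $\cR^H$ a complex of $\tilde A$-modules.

\begin{proposition}\label{koszul}
The scheme $Z$ is smooth, and $R\Gamma(Z,\cO_Z)\simeq A\otimes^L_{\tilde A}\cR^H$.
\end{proposition}

\begin{proof}
Write $\Aff=\prod_b\Aff_b$, where $\Aff_b=\Hom(\bigoplus_{hg=b}R_{tg},R_b)$. Let $\Aff^\circ$ be the open set on which the component in $\Aff_X$ is surjective for every $X\in\cX$. The quotient $\Aff^\circ/H$ is a vector bundle over a tower of Grassmann bundles, and the relations cut out $\tilde Z$ in it.

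The relations do not involve $\infty$, so delete that object for the moment. In global dimension at most two, the cokernel of the derivative of the relations at a module $R$ is $\Ext^2(R,R)$; this is read off from the minimal bimodule resolution \cite{BK}. For $R=\cB(o,-)/U$ this group is $\Ext^1(U,I/U)$. It vanishes, since $\Ext^1(U,I)=\Ext^2(U,U)=0$ by Lemma \ref{functors}. So $\tilde Z$ is smooth, the Koszul complex resolves its structure sheaf, and $R\Gamma(\tilde Z,\cO)\simeq R\Gamma(\Aff^\circ,\cR)^H$.

We claim that $\cR^H\to R\Gamma(\Aff^\circ,\cR)^H$ is a quasi-isomorphism. It suffices to prove this with the Koszul differential omitted. Factor $\cR$ according to the heads $b$ of the arrows and relations, and use the K\"unneth formula. Shrink the spaces $\Aff_X$ one at a time, following the order of the objects of $\cB$. At the step $X$, the group $GL(R_X)$ acts trivially on the earlier factors. It acts polynomially on the later ones, which have not been shrunk yet. On the exterior algebra of the relations ending in $X$, its weights have all coordinates at least $-\sum_{h\rho=X}r_{t\rho}$. By Lemmas \ref{category}(3) and \ref{bott}, the step does not change the invariants. This proves the claim.

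As $J$ is injective, $\tilde Z$ is the kernel of a surjection from the trivial bundle $\Gr\times\HH$ to the bundle with fibres $\Hom(U,J)$. In particular $\Gr$ is smooth, and $\tilde Z\subset\Gr\times\HH$ is the zero scheme of a regular section. Its pullback to $\Gr\times\Rep(Q,d)$ cuts out $Z$. At a point $(U,M)$ of $Z$ we have $U(P_x)=\Hom(P_x,M)=W_x$ by a dimension count. So the derivative of the section in the direction of $M$ is the identity map of
\[\Rep(Q,d)=\bigoplus_a\Hom(U(P_{ta}),W_{ha})=\Hom(U,J).\]
Hence $Z$ is smooth and the pulled back section is regular. Comparing the Koszul complexes of the two sections gives $R\Gamma(Z,\cO)\simeq A\otimes_{\tilde A}^LR\Gamma(\tilde Z,\cO)$.
\end{proof}

\section{Main results}\label{sec3}

\subsection{Three lemmas}
For a nilpotent endomorphism $\phi$ of a representation $M$ and $k\ge1$, put
\[u^k(\phi)=\udim(\ker\phi\cap\im\phi^{k-1})=\udim M/(\im\phi+\ker\phi^{k-1}).\]
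Its entry at $x$ is the number of Jordan blocks of $\phi_x$ of size at least $k$. The following count is the one underlying Hua's formula \cite{Hu}.

\begin{lemma}\label{jordan}
Let $M$ be a representation of any quiver $Q'$, and let $\Omega\subset\End(M)$ be a nonempty closed set of nilpotent elements. Then some $\phi\in\Omega$ satisfies
\[\dim\End(M)-\dim\Omega\ge\sum_{k\ge1}E_{Q'}(u^k(\phi)).\]
\end{lemma}

\begin{proof}
Choose a Jordan type $(u^k)$ such that the set $\Sigma\subset\End(M)$ of elements of this type has $\dim(\Sigma\cap\Omega)=\dim\Omega$. Put $G=GL(\udim M)$. The intertwiners between nilpotent operators of types $(c^k)$ and $(c'^k)$ form a space of dimension $\sum_kc^kc'^k$. So the tuples $(\phi_x)$ of type $(u^k)$ form a $G$-orbit of dimension $\dim G-\sum_{k,x}(u_x^k)^2$. The pairs $(M',\phi)$ with $\phi\in\End(M')$ of this type form a vector bundle of rank $\sum_{k,a}u^k_{ta}u^k_{ha}$ over that orbit. Its total dimension is $\dim G-\sum_kE_{Q'}(u^k)$. The pairs with $M'\cong M$ form a subset of dimension $\dim G-\dim\End(M)+\dim\Sigma$, and the inequality follows.
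\end{proof}

Let $\tilde Q$ be the quiver with vertices $x^+,x^-$ for $x\in Q_0$, with arrows $1_x:x^-\to x^+$, and with arrows $a:(ha)^-\to(ta)^+$ for $a\in Q_1$. The next lemma is a step in the proof of the main inequality of \cite{LW}.

\begin{lemma}\label{split}
Let $(u^+,u^-)$ be a dimension vector of $\tilde Q$ such that $u_x^-\le\sum_{ha=x}u^+_{ta}$ and $u_x^+\le\sum_{ta=x}u^-_{ha}$ for all $x$. Then $E_{\tilde Q}(u^+,u^-)\ge E_Q(u)$, where $u_x=\max(u_x^+,u_x^-)$.
\end{lemma}

\begin{proof}
If $u_x^-<u_x^+$, raise $u_x^-$ to $u_x^+$. This changes $E_{\tilde Q}$ by $(u_x^+-u_x^-)(u_x^--\sum_{ha=x}u_{ta}^+)\le0$, and it preserves the hypotheses at the other vertices. The case $u_x^+<u_x^-$ is symmetric. After treating all the vertices we arrive at $E_{\tilde Q}(u,u)=E_Q(u)$.
\end{proof}

The third lemma is a model for $\bL^{r,s}$, Howe dual to the one in \cite{PW,AW,Sa}. Let $L^0,L^1$ be vector spaces of dimension $s$. Consider the super vector spaces
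\[N=L^0\oplus L^1,\qquad N'=L^{1*}\oplus L^{0*},\]
where in each case the first summand is even and the second is odd. The Lie superalgebra $\fg=\mathfrak{gl}(N)$ acts on both, preserving the natural odd pairing between them. We have $\fg=\fg_-\oplus\fg_0\oplus\fg_+$, with $\fg_+=\Hom(L^0,L^1)$ and $\fg_-=\fg_+^*$. Let $\chi=(\det L^1\otimes\det L^{0*})^r$, a one-dimensional $\fg$-module. We work with $\fg$-modules that are semisimple over $\fg_0$, and we allow homomorphisms of either parity.

We use the following facts from \cite{BR,Ka}, and their analogues for $N'$. The module $\Sc_\lambda N$ is zero if $\lambda$ has Durfee rank greater than $s$. The others are simple and pairwise non-isomorphic. If $\lambda=\kappa_{0,s}(\alpha,\gamma)$ has Durfee rank exactly $s$, then $\Sc_\lambda N$ is typical, hence projective and injective among finite dimensional modules. Its pieces of largest and of smallest degree in $L^1$ are then
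\[\Sc_\alpha L^0\otimes\Sc_\gamma L^1\otimes(\det L^1)^s\quad\text{and}\quad\Sc_\alpha L^0\otimes\Sc_\gamma L^1\otimes(\det L^0)^s.\]
A simple $\fg$-module is determined by its piece of largest degree.

Put
\[\cF=\Sym(C\otimes N\oplus C'\otimes N')=\bigoplus_{\lambda,\nu}\Sc_\lambda C\otimes\Sc_\nu C'\otimes\Sc_\lambda N\otimes\Sc_\nu N'.\]
Let $\Delta$ be the $\bS$-linear second order operator on $\bS\otimes\cF$ that contracts a pair of generators $c\otimes\ell$ and $c'\otimes\ell'$ to $\langle\ell,\ell'\rangle\,c\otimes c'\in\bS$. It is $\fg$-equivariant. It is odd and has constant coefficients, so $\Delta^2=0$. As it removes one box from $\lambda$ and one from $\nu$, it descends to $\bS\otimes\overline{\cF}$, where $\overline{\cF}$ is the quotient of $\cF$ by the summands in which $\lambda$ or $\nu$ has Durfee rank less than $s$.

\begin{lemma}\label{model}
There is an isomorphism of complexes $\bL^{r,s}\cong\Hom_\fg(\chi,\bS\otimes\overline{\cF})$. Homological degree $i$ corresponds to degree $i+rs$ in $N$.
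\end{lemma}

\begin{proof}
Let $\lambda=\kappa_{0,s}(\alpha,\gamma)$ and $\nu=\kappa_{0,s}(\beta,\eta)$. A nonzero map $\chi\to\Sc_\lambda N\otimes\Sc_\nu N'$ is the same as an isomorphism $\iota:\chi\otimes(\Sc_\nu N')^*\to\Sc_\lambda N$. Comparing the pieces of largest degree, we see that one exists exactly when $\gamma=\beta+(r^s)$ and $\eta=\alpha+(r^s)$. This means $\lambda=\kappa_{r,s}(\alpha,\beta)$ and $\nu=\kappa_{r,s}(\beta,\alpha)$. So the two complexes have the same terms.

On the summand $(\alpha,\beta)$, an equivariant linear differential is given by one scalar for each corner box of $\alpha$ or $\beta$. Let $(\lambda^-,\nu^-)$ result from removing such a box. By (S1), the scalar for $\Delta$ is a nonzero multiple of the composite
\[\chi\otimes(\Sc_{\nu^-}N')^*\to\chi\otimes(\Sc_\nu N')^*\otimes N'\xrightarrow{\ \iota\ }\Sc_\lambda N\otimes N'\to\Sc_{\lambda^-}N,\]
whose outer maps are adjoint to Pieri inclusions. Both ends are isomorphic to the simple injective module $\Sc_{\lambda^-}N$. Its multiplicity in the middle is $\dim\Hom_\fg(\Sc_\lambda N,\Sc_{\lambda^-}N\otimes N)=1$. Hence the composite is nonzero, and all the scalars for $\Delta$ are nonzero.

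Suppose that the complexes have been identified in degrees below that of $(\alpha,\beta)$. For any two corner boxes, the vanishing of the square of the differential imposes a linear relation on the two corresponding scalars. By (S2) both of its coefficients are nonzero. So the differential on $(\alpha,\beta)$ is determined up to a factor. It is nonzero in both complexes, by the previous paragraph and Lemma \ref{nonzero}. Rescaling the summand extends the identification.
\end{proof}

\subsection{The resolution}
Take ordinary or super vector spaces $N_X,N'_X$ for $X\in\cX$, and put
\begin{equation}\label{defP}
\cP=\Sym\Big(\bigoplus_XI(X)\otimes N_X\ \oplus\ \bigoplus_{X<Y}N'_Y\otimes\Hom(X,Y)\otimes N_X\ \oplus\ \bigoplus_XN'_X\otimes J(X)^*\Big).
\end{equation}
We view a generator as a morphism of $\cB$. Its head, if it is $X\in\cX$, carries a \emph{label} from $N_X$. Its tail, if it is $X\in\cX$, carries a label from $N'_X$.

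Let $\ul=(s_X,\alpha_X,\beta_X)_{X\in\cX}$, where $s_X\ge0$ and $\alpha_X,\beta_X$ are partitions with at most $s_X$ parts. Put
\[\lambda_X=\kappa_{r_X,s_X}(\alpha_X,\beta_X),\quad\nu_X=\kappa_{r_X,s_X}(\beta_X,\alpha_X),\quad D(\ul)=\sum_X\big(s_X^2+|\alpha_X|+|\beta_X|\big).\]
Let $\cP_{\ul}$ be the multiplicity space of $\bigotimes_X\Sc_{\lambda_X}N_X\otimes\Sc_{\nu_X}N'_X$ in the polynomial functor \eqref{defP}. It is a finite dimensional $GL(d)$-module, which can be computed by the Cauchy and Littlewood--Richardson rules.

\begin{theorem}\label{thm:res}
Let $Q$ be any quiver without oriented cycles, and let $V$ be preprojective. Then $K[\OV]$ has an equivariant free resolution $\bG_\bullet$ with
\[\bG_i=\bigoplus_{D(\ul)=i}A\otimes\cP_{\ul}.\]
The variety $\OV$ is normal and has rational singularities. Its ideal is generated by the minors of size $r_X+1$ of the maps $\delta_M:I(X)\to J(X)$, for $X\in\cX$.
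\end{theorem}

\begin{proof}
Now let $\bS=\Sym(\bigoplus_XC_X\otimes C'_X)$. We consider $\bS$-modules $\cM$ that are polynomial functors of the spaces $C_X,C'_X$. We first define an exact functor $\Theta$ from such modules to complexes of $\tilde A$-modules. It uses the description of $\bS$-modules by walled Brauer diagrams, as in \cite{SS}.

Let $\mathsf h,\mathsf t$ be finite sets whose elements are coloured by $\cX$. Take for $C_X$ and $C'_X$ the spaces with bases the elements of colour $X$ in $\mathsf h$ and in $\mathsf t$. Let $\cM[\mathsf h,\mathsf t]$ be the weight space of $\cM$ of weight $(1,\dots,1)$. If $c,c'$ are new elements of the same colour, multiplication by $c\otimes c'$ gives a map $\cM[\mathsf h,\mathsf t]\to\cM[\mathsf h\sqcup c,\mathsf t\sqcup c']$. We say that it \emph{joins} $c$ to $c'$.

A \emph{word} $w$ is a finite sequence of arrows of $\tilde\Gamma$, composable or not. Let $\mathsf h(w)$ be the set of positions whose arrow has its head in $\cX$, coloured by that head. Define $\mathsf t(w)$ in the same way using tails. Put
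\[\Theta(\cM)=\bigoplus_{l\ge0}\Big(\bigoplus_{w\text{ of length }l}\cM[\mathsf h(w),\mathsf t(w)]\Big)_{\mathfrak S_l},\]
where interchanging two arrows of degree one introduces a sign. To \emph{insert} a path of $\Gamma$ means to add its arrows to the word and to join the head of each to the tail of the next. The differential replaces an arrow $\epsilon_\rho$ by the inserted combination of paths $\rho$, following the Leibniz rule. An element of $\HH^*$ acts by inserting its lifting. Insertions commute, so $\Theta(\cM)$ is a complex of $\tilde A$-modules. The group $GL(d)$ acts through its linear action on the arrows. Clearly $\Theta$ is exact. We compute it in two cases.

First let $\cM$ be the tensor product over $X$ of the rings \eqref{fft} with $r=r_X$. Then $\cM[\mathsf h,\mathsf t]$ is the space of $H$-invariants in a tensor product with one factor $R_X^*$ for each head of colour $X$ and one factor $R_X$ for each tail of colour $X$. Joining inserts an identity tensor. Hence $\Theta(\cM)=\cR^H$.

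Next let $\cM=\bS\otimes\Sym(\bigoplus_XC_X\otimes N_X\oplus C'_X\otimes N'_X)$. A basis element of $\cM[\mathsf h,\mathsf t]$ consists of a colour-preserving partial matching of heads with tails, and a basis label on each unmatched element. Since $\tilde\Gamma$ has no oriented cycles, the matching assembles a word into a collection of paths. With $N'_o=N_\infty=K$ we obtain
\begin{equation}\label{paths}
\Theta(\cM)=\Sym\Big(\bigoplus_{b\ne c}N'_b\otimes\tilde\cB(b,c)\otimes N_c\Big),
\end{equation}
with the differential induced from $\tilde\cB$. By Lemma \ref{category}(2), its homology is $\tilde A\otimes\cP$, in degree zero. Taking multiplicity spaces, we find that $\Theta(\bS\otimes\bigotimes_X\Sc_{\lambda_X}C_X\otimes\Sc_{\nu_X}C'_X)$ has homology $\tilde A\otimes\cP_{\ul}$, in degree zero.

Apply $\Theta$ to the resolution $\bL=\bigotimes_X\bL^{r_X}$. The resulting double complex shows that $\cR^H$ is quasi-isomorphic to the complex $H_0\Theta(\bL)$ of free $\tilde A$-modules. Define
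\[\bG_\bullet=A\otimes_{\tilde A}H_0\Theta(\bL).\]
By \eqref{lascoux} it has the stated terms, and by Proposition \ref{koszul} it represents $R\Gamma(Z,\cO_Z)$. Hence $H^j(Z,\cO_Z)=0$ for $j>0$, and $\bG_\bullet$ resolves $\Gamma(Z,\cO_Z)$. We have $\bG_0=A$ and
\[\bG_1=\bigoplus_XA\otimes\textstyle\bigwedge^{r_X+1}I(X)\otimes\bigwedge^{r_X+1}J(X)^*.\]
The first differential of $\bL$ is an alternating sum over matchings, so $\bG_1\to\bG_0$ is given by the minors in the statement. If $\mathfrak a$ is the ideal they generate, then $A/\mathfrak a=\Gamma(Z,\cO_Z)$.

Since $Z$ is smooth, $Y=\operatorname{Spec}A/\mathfrak a$ is normal. Each of its components is $GL(d)$-stable, so contains the origin. Thus $Y$ is irreducible and $Z$ is connected. The points $M\in Y$ with $M\in\cC$ and $\dim\Hom(X,M)=\dim\Hom(X,V)$ for all $X\in\cX$ form an open subset. This subset is $O_V$, because the matrix $(\dim\Hom(X,X'))_{X,X'\in\cX}$ is unitriangular. Hence $Y=\OV$. Over $M\in O_V$ the only point of $Z$ is $U=\Hom(-,M)$. So $Z\to\OV$ is a desingularization, and the vanishing above says that the singularities are rational.
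\end{proof}

\begin{remark}\label{noproj}
If $\cP_{\ul}\ne0$, then $s_P=0$ for every projective $P\in\cX$. Otherwise take the smallest projective $P$ with $s_P>0$. Any $X<P$ with $\Hom(X,P)\ne0$ is projective, so $\lambda_X$ is empty. Then $\cP_{\ul}$ has the tensor factor $\Sc_{\nu_P}J(P)^*$. This is zero, since $\nu_P$ has more than $r_P=\dim J(P)$ parts.
\end{remark}

\subsection{The inequality}
The degree $D(\ul)$ contains only the diagonal terms $s_X^2$. To reach the Euler form we have to find cancellations in $\bG_\bullet$. For $\phi\in\End(T)$ put
\[h_x^+(\phi)=\dim\ker\big(\phi^*\text{ on }\Hom(T,S_x)\big),\qquad h_x^-(\phi)=\dim\coker\big(\phi^*\text{ on }\Ext^1(T,S_x)\big).\]

\begin{proposition}\label{key}
Let $\mu$ be a weight of $\bF_i$. Then there are a representation $T\in\cC$ without projective summands and a nonempty closed set $\Omega\subset\rad\End(T)$ such that, for every $\phi\in\Omega$,
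\[i\ \ge\ \dim\End(T)-\dim\Omega+\sum_v\dist\big(\mu_v,\,[-h^-_{x(v)}(\phi),\,h^+_{x(v)}(\phi)]\big).\]
\end{proposition}

\begin{proof}
\emph{Step 1: one strand.} Put $\theta(\cM)=K\otimes_{\tilde A}H_0\Theta(\cM)$, where $\tilde A\to K$ is evaluation at $\delta_0$. The weight $\mu$ occurs in $H_i(K\otimes_A\bG_\bullet)=H_i(\theta(\bL))$. The filtration of $\bL$ by $\sum s_X$ is finite and split in each degree. So $\mu$ occurs in the $i$th homology of $\cD=\theta(\bigotimes_X\bL^{r_X,s_X})$ for some $(s_X)$. Put $T=\bigoplus_XX^{s_X}$. By Remark \ref{noproj} it has no projective summand.

For each $X$ take $N_X=L^0_X\oplus L^1_X$ and $N'_X$ as in Lemma \ref{model}. Now let $\fg,\fg_0,\fg_\pm$ denote the direct sums over $X$, and let $\chi$ be the tensor product of the characters. By \eqref{paths}, $\theta(\bS\otimes\bigotimes_X\cF_X)=\cP$. The operator $\Delta$ acts on $\cP$ by choosing two generators, pairing the label on the head of one with the label on the tail of the other, and composing the two morphisms. A composite in $\cB(o,\infty)=\HH^*$ is evaluated at $\delta_0$.

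Let $\cP'$ be the summand of $\cP$ on which the degree in $N_X$ equals the degree in $N'_X$ for all $X$. Let $\overline{\cP}$ be its quotient corresponding to $\bigotimes\overline{\cF}_X$. Grade these complexes by the total degree $e$ in the $N_X$. Each $\overline{\cP}_e$ is a finite dimensional injective $\fg$-module. By Lemma \ref{model} we have $\cD=\Hom_\fg(\chi,\overline{\cP})$, and in this grading $\mu$ occurs in its homology in degree $e_0=i+\sum r_Xs_X$.

\emph{Step 2: removing the $\fg$-invariance.} Let $p$ be the number of even labels in a monomial of $\cP$. The operator $\Delta$ lowers $p$ by one. We claim that $\mu$ occurs in the homology of $\cP$ in some degree
\begin{equation}\label{pbound}
p\le i-\sum_Xs_X^2.
\end{equation}

Put $\fp=\fg_0\oplus\fg_-$ and $M_k=\chi\otimes\Sym^k\fg_+$, with $\fg_-$ acting trivially. Put $M_{k,l}=M_k\otimes\det\fg_+\otimes\Sym^l\fg_+$. Here $\Sym$ and $\det$ treat $\fg_+$ as an ordinary vector space. The Koszul resolution over $\bigwedge\fg_+$ and the dual of the one over $\bigwedge\fg_-$ give exact sequences of $\fg$-modules
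\begin{gather*}
\cdots\to\Ind_\fp^\fg M_1\to\Ind_\fp^\fg M_0\to\chi\to0,\\
0\to\Ind_\fp^\fg M_k\to\Ind_{\fg_0}^\fg M_{k,0}\to\Ind_{\fg_0}^\fg M_{k,1}\to\cdots.
\end{gather*}
Applying the exact functor $\Hom_\fg(-,\overline{\cP})$, we obtain exact sequences of complexes
\begin{equation}\label{two}
0\to\cD\to\cD^0\to\cD^1\to\cdots,\qquad\cdots\to\cD^{k,1}\to\cD^{k,0}\to\cD^k\to0,
\end{equation}
where $\cD^{k,l}=\Hom_{\fg_0}(M_{k,l},\overline{\cP})$.

In fact $\cD^{k,l}=\Hom_{\fg_0}(M_{k,l},\cP')$. To see this, fix $X$ and drop it from the notation. The module $M_{k,l}$ is $(\det L^1)^{r+s}$ times a polynomial representation of $GL(L^1)$. So its highest weights have last coordinate at least $s$. If $\lambda$ has Durfee rank less than $s$, then the highest weights of $GL(L^1)$ on $\Sc_\lambda N\otimes\Sc_\nu N'$ have last coordinate at most $\lambda_s^\dagger<s$. The same argument applies to $\nu$, with $L^{0*}$ in place of $L^1$.

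Comparing total degrees in the spaces $L^1_X$ shows that on $\cD^{k,l}$ the two gradings are related by
\begin{equation}\label{gradings}
e=p+\sum_Xs_X(r_X+s_X)+k+l.
\end{equation}
For fixed $p$, the degree $e$ is bounded on $\cP'$. Indeed, the generators in $I(X)\otimes L^1_X$ are odd, so
\[\deg_{N_X}\le p+s_X\dim I(X)+\sum_{Y>X}\deg_{N'_Y},\]
and $\deg_{N'_Y}=\deg_{N_Y}$. By \eqref{gradings}, the complex $\cD^{k,0}$ and its quotient $\cD^k$ therefore vanish in degree $e_0+k$ for large $k$.

Dimension shifting in the first sequence of \eqref{two} now shows that $\mu$ occurs in $H_{e_0+k}(\cD^k)$ for some $k$. By the second sequence it occurs in $H_{e_0+k-l}(\cD^{k,l})$ for some $l$. By \eqref{gradings} this degree corresponds to $p=i-\sum s_X^2-2l$. Since $\Hom_{\fg_0}(M_{k,l},-)$ is exact, the claim follows.

\emph{Step 3: a Koszul complex on $\rad\End(T)$.} Filter $\cP$ by the number of even labels carried by generators from the middle summand of \eqref{defP}. This filtration is finite for each $p$. A term of $\Delta$ preserves this number if the even label that it uses sits on a generator from an outer summand. All other terms lower it. So the associated graded complex is the tensor product of a complex $\cK$ with the free supercommutative algebra on the middle generators having an even label. The second factor has zero differential, weight zero and nonnegative degrees. Hence $\mu$ occurs in $H_p(\cK)$ for some $p$ satisfying \eqref{pbound}.

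To describe $\cK$, put $T^j=\bigoplus_XX\otimes L_X^{j*}$ for $j=0,1$, and $\fn=\rad(T^1,T^0)$. Then
\[\cK=\Sym I(T^0)\otimes\textstyle\bigwedge I(T^1)\otimes\bigwedge J(T^0)^*\otimes\Sym J(T^1)^*\otimes\Sym\fn,\]
graded by the total degree in the first and fourth factors. Let $K[\fn]=\Sym\fn^*$ act on $\Sym\fn$ by differentiation. Then $\cK=\cE\otimes_{K[\fn]}\Sym\fn$, where $\cE$ is a complex of free $K[\fn]$-modules of finite rank. The fibre $\cE(\phi)$ at $\phi\in\fn$ is the product of the first four factors. Up to signs, its differential is the sum of four terms: the derivations induced by
\[I(\phi):I(T^0)\to I(T^1),\qquad J(\phi)^*:J(T^1)^*\to J(T^0)^*,\]
and the contractions of $I(T^j)$ with $J(T^j)^*$ through $\delta_0$, for $j=0,1$.

The module $\Sym\fn$ is the top local cohomology of $K[\fn]$ at the origin. So for a finitely generated module $\mathcal H$,
\[\Tor_k^{K[\fn]}(\mathcal H,\Sym\fn)=H_{\{0\}}^{\dim\fn-k}(\mathcal H),\]
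and this vanishes if $k$ is less than the codimension of the support of $\mathcal H$. Let $\cE_\mu$ be the summand of $\cE$ of weight $\mu$. The spectral sequence $\Tor_k(H_m(\cE_\mu),\Sym\fn)\Rightarrow H_{k+m}(\cK)_\mu$ gives an $m$ such that the support $\Omega$ of $H_m(\cE_\mu)$ is nonempty and $p\ge m+\dim\fn-\dim\Omega$. Identify $T^0$ and $T^1$ with $T$. Then $\fn=\rad\End(T)$ and $\dim\End(T)=\sum s_X^2+\dim\fn$. So \eqref{pbound} gives
\begin{equation}\label{mbound}
i\ge\dim\End(T)-\dim\Omega+m.
\end{equation}
By Nakayama's lemma, for each $\phi\in\Omega$ the weight $\mu$ occurs in the homology of $\cE(\phi)$ in some degree at most $m$.

\emph{Step 4: the fibres.} The functors $I$ and $J$ are the direct sums of their weight spaces $I^v$ and $J^v$. The map $\delta_0$ takes $I^v$ to $J^v$, with kernel $\Hom(-,S_x)$ and cokernel $\Ext^1(-,S_x)$, where $x=x(v)$. Hence $\cE(\phi)=\bigotimes_v\cE^v$. Consider the total complex formed by $\phi$ and $\delta_0$,
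\[B_1=I^v(T^0)\longrightarrow B_0=I^v(T^1)\oplus J^v(T^0)\longrightarrow B_{-1}=J^v(T^1).\]
Its homology groups $H_1,H_0,H_{-1}$ have dimensions $h^+$, $h^++h^-$, $h^-$, where $h^\pm=h_x^\pm(\phi)$. Using $\bigwedge J^v(T^0)^*=\bigwedge J^v(T^0)\otimes\det J^v(T^0)^*$, we can write
\[\cE^v=\Sym B_1\otimes\textstyle\bigwedge B_0\otimes\Sym B_{-1}^*\otimes\det J^v(T^0)^*.\]
The differential removes a factor from $\Sym B_1$ and wedges with its image in $B_0$, or removes a factor from $\Sym B_{-1}^*$ and contracts with its image in $B_0^*$.

Split $B_\bullet$ into its homology and copies of the complex $K\xrightarrow{\sim}K$. A copy in degrees $1,0$ contributes a tensor factor with homology $K$, of degree zero and weight zero. A copy in degrees $0,-1$ contributes a factor with homology $K$, of degree zero and weight one. There are $\dim J^v(T)-h^-$ copies of the second kind. So the homology of $\cE^v$ is
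\[\Sym H_1\otimes\textstyle\bigwedge H_0\otimes\Sym H_{-1}^*,\]
with weights shifted by $-h^-$. In degree $m_v$ its weights lie in $[-h^--m_v,\,h^++m_v]$. Therefore $m\ge\sum_v\dist(\mu_v,[-h^-_{x(v)},h^+_{x(v)}])$, and \eqref{mbound} completes the proof.
\end{proof}

\begin{theorem}\label{main}
Let $Q$ be a quiver without oriented cycles, let $\tau^nV=0$, and let $\mu$ be a weight of the term $\bF_i$ of the minimal free resolution of $K[\OV]$.
\begin{enumerate}
\item There is a representation $T'$ with $\tau^nT'=0$ such that
\[i\ \ge\ E_Q(\udim T')+\sum_v\dist\big(\mu_v,\,[-\dim\Ext^1(T',S_{x(v)}),\,\dim T'_{x(v)}]\big).\]
\item If $Q$ is Dynkin, so that $V$ is arbitrary, there is a dimension vector $u$ such that
\[i\ \ge\ E_Q(u)+\sum_v\big(|\mu_v|-u_{x(v)}\big)_+.\]
\end{enumerate}
\end{theorem}

\begin{proof}
Take $T$ and $\Omega$ from Proposition \ref{key}.

(1) Choose $\phi\in\Omega$ by Lemma \ref{jordan}, and put $T'=\ker\phi$. Each $u^k(\phi)$ is the dimension vector of a subrepresentation of $T$. So \eqref{positive} gives $\dim\End(T)-\dim\Omega\ge E_Q(\udim T')$. Moreover $h_x^+(\phi)=\dim\Hom(\coker\phi,S_x)\le\dim T'_x$. Since $\Ext^1(-,S_x)$ is right exact, $h_x^-(\phi)=\dim\Ext^1(T',S_x)$.

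(2) We apply Lemma \ref{jordan} to a representation of $\tilde Q$ instead. Any representation $M$ of $\tilde Q$ defines a map of projective representations of $Q$,
\[\partial_M:\bigoplus_xP_x\otimes M_x^-\to\bigoplus_xP_x\otimes M_x^+,\qquad\pi\otimes z\mapsto\sum_{ha=x}\pi a\otimes M_a(z)-\pi\otimes M_{1_x}(z).\]
The standard projective resolution of $T$ is $\partial_{\tilde T}$, where $\tilde T_x^+=T_x$ and $\tilde T_x^-=\bigoplus_{ha=x}T_{ta}$. Here $\tilde T_a$ is the projection and $\tilde T_{1_x}=\sum_{ha=x}T_a$. Choose a subrepresentation $M\subset\tilde T$ that is minimal subject to two conditions: it is stable under $\End(T)$, and $\coker\partial_M\to T$ is an isomorphism.

The maps $M_x^-\to\bigoplus_{ha=x}M_{ta}^+$ are injective, as they are for $\tilde T$. We claim that the maps $\bigoplus_{ta=x}M_{ha}^-\to M_x^+$ are surjective. Let $C$ be the cokernel at $x$. The induced map $M_x^-\to C$ is onto. Otherwise $M$ would map onto the simple representation at $x^+$, and then $T$ would map onto $P_x$, although it has no projective summand. So $M$ maps onto the representation $C\xrightarrow{=}C$ supported on $x^\pm$, for which $\partial$ is an isomorphism. The kernel again satisfies both conditions. Thus $C=0$ by minimality.

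Passing to $\coker\partial_M$ gives a map $\End(M)\to\End(T)$, which is left inverse to restriction. It is injective, because $M_x^+\subset T_x$ and $M_x^-\subset\bigoplus_{ha=x}M_{ta}^+$. Hence $\End(M)=\End(T)$. Lemma \ref{jordan} now gives $\phi\in\Omega$ whose Jordan type $(u^k)$ on $M$ satisfies
\[\dim\End(T)-\dim\Omega\ge\sum_kE_{\tilde Q}(u^k).\]
Each $u^k$ is the dimension vector both of a subrepresentation and of a quotient of $M$. By the previous paragraph it satisfies the hypotheses of Lemma \ref{split}. As $E_Q$ is positive definite, the sum is at least $E_Q(u)$, where $u_x=\max(u^1_{x^+},u^1_{x^-})$.

Finally, $\Hom(T,S_x)$ is a subspace of $(M_x^+)^*$ and $\Ext^1(T,S_x)$ is a quotient of $(M_x^-)^*$, compatibly with $\phi$. The number of Jordan blocks does not grow on passing to a subspace or a quotient. Hence $h_x^\pm(\phi)\le u_x$, and Proposition \ref{key} gives the inequality.
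\end{proof}

The first consequence is a bound that depends neither on $V$ nor on its dimension vector.

\begin{corollary}\label{cor:weights}
Let $Q$ be Dynkin with Cartan matrix $\mathsf C$, and let $\mu$ be a weight of $\bF_i$. If $\Sigma$ is a set of basis vectors with $w_x$ elements at the vertex $x$, then
\[\sum_{v\in\Sigma}|\mu_v|\le i+\tfrac12\,w^{T}\mathsf C^{-1}w.\]
In particular $|\mu_v|$ is at most $i+3$, $i+6$, $i+15$ in types $E_6$, $E_7$, $E_8$ respectively.
\end{corollary}

\begin{proof}
By Theorem \ref{main}(2) the sum is at most $i+w\cdot u-\frac12u^T\mathsf Cu$. This is largest at $u=\mathsf C^{-1}w$. In type $E$ the largest diagonal entries of $\mathsf C^{-1}$ are $6$, $12$ and $30$.
\end{proof}

The second consequence bounds the degrees of the syzygies. The sums in its statement are those that count Bott exchanges in \cite{Su}.

\begin{corollary}\label{cor:degrees}
Let $V$ be any representation of a source-sink Dynkin quiver, and suppose that $\bF_i$ has a generator of degree $i+j$. Then there is a dimension vector $u$ with $E_Q(u)\le i$ such that, for every subrepresentation $V'\subset V$,
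\[j\ \le\ i-E_Q(u)+\sum_{x\text{ source}}u_x\dim(V/V')_x+\sum_{x\text{ sink}}u_x\dim V'_x.\]
\end{corollary}

\begin{proof}
All modules below are polynomial in $W_x$ at sources and in $W_x^*$ at sinks, so we index them by tuples of partitions. Let $\mu$ index a summand of $\Tor_i$ in degree $i+j$, and choose $u$ by Theorem \ref{main}(2). By the Koszul complex, $\mu$ occurs in $K[\OV]_j\otimes\bigwedge^iA_1$. So $K[\OV]_j$ has a summand indexed by partitions $\nu_x\subset\mu_x$.

Choose bases adapted to $V'$. Mark the basis vectors outside $V'$ at sources and those inside $V'$ at sinks, and let $g_x$ be the number of marked vectors at $x$. Some weight vector of the summand $\nu$ is nonzero at $V$, hence so is some monomial of the same weight and degree. Each of its $j$ variables involves a marked vector. Therefore
\[j\le\sum_x\sum_{k\le g_x}\nu_{x,k}\le\sum_xg_xu_x+\sum_{x,k}(\mu_{x,k}-u_x)_+\le\sum_xg_xu_x+i-E_Q(u).\qedhere\]
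\end{proof}

\section{Examples}\label{sec4}

\begin{example}
Let $Q$ be $1\to2$ and let $V$ have rank $r$. The only non-projective indecomposable is $X=S_1$, with $I(X)=W_1$, $J(X)=W_2$ and $r_X=r$. By Remark \ref{noproj}, $\bG_\bullet$ is Lascoux's resolution. For the highest weight of the term $(s,\alpha,\beta)$ and $T'=S_1^s$, the right hand side in Theorem \ref{main}(1) is $s^2+|\alpha|+|\beta|$. This is exactly the homological degree.
\end{example}

\begin{example}
For any $Q$ and any preprojective $V$, the relations among the minors of Theorem \ref{thm:res} are generated by $\bG_2$. Each $X\in\cX$ contributes
\[\textstyle\Sc_{(2,1^{r_X})}I(X)\otimes\bigwedge^{r_X+2}J(X)^*\ \oplus\ \bigwedge^{r_X+2}I(X)\otimes\Sc_{(2,1^{r_X})}J(X)^*.\]
Each pair $X<Y$ and each $k\ge0$ contribute
\[\textstyle\Sym^k\Hom(X,Y)\otimes\bigwedge^{r_X+1-k}I(X)\otimes\bigwedge^{r_X+1}J(X)^*\otimes\bigwedge^{r_Y+1}I(Y)\otimes\bigwedge^{r_Y+1-k}J(Y)^*.\]
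For instance, let $Q$ be the wild quiver with three arrows $1\to2$, and let $n=2$. The non-projective members of $\cX$ are $X$ and $Y$, of dimension vectors $(3,8)$ and $(8,21)$, and $\dim\Hom(X,Y)=3$. Let $V=P\oplus X^b\oplus Y^c$ with $P$ projective. Then
\[r_X=3d_1+8d_2-b-3c,\qquad r_Y=8d_1+21d_2-c,\]
and the two corresponding families of minors generate the prime ideal of $\OV$.
\end{example}

\begin{example}\label{ex:sharp}
We show that \eqref{eq:main} is sharp. Let $Q$ be a connected source-sink Dynkin quiver with at least two vertices. For a dimension vector $u$, let $d_x$ be the sum of the $u_y$ over the neighbours $y$ of $x$. Assume that $u_x\le d_x\le2u_x$ for all $x$. This holds for every multiple of the highest root.

Put $\beta_x=u_x$ at sources and $\beta_x=d_x-u_x$ at sinks. The representations of dimension $d$ having a subrepresentation of dimension $\beta$ form a $1$-step orbit closure. By \cite[\S3]{LW} its $\Tor_i$ is
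\[\bigoplus_jH^j\Big(\prod_x\Gr(\beta_x,W_x),\textstyle\bigwedge^{i+j}\xi\Big),\qquad\xi=\displaystyle\bigoplus_a\mathcal U_{ta}\otimes\mathcal Q_{ha}^*,\]
where $\mathcal U_x$ and $\mathcal Q_x$ are the tautological subbundle and quotient bundle. The top exterior power of $\xi$ is the canonical bundle twisted by $\bigotimes_x(\det W_x)^{\pm u_x}$, with the plus sign at sources. So this character occurs in $\bF_i$ for
\[i=\sum_au_{ta}u_{ha}-\sum_xu_x(d_x-u_x)=E_Q(u).\]
For any dimension vector $u'$, convexity gives $E_Q(u')\ge E_Q(u)+\sum_x(2u_x-d_x)(u'_x-u_x)$. Since $0\le2u_x-d_x\le d_x$, we obtain
\[E_Q(u')+\sum_xd_x(u_x-u'_x)_+\ge E_Q(u).\]
Thus the minimum in \eqref{eq:main} is attained at $u$ and equals $i$.
\end{example}

\end{document}
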